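\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[centering,width=6in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title[A singular Salem measure of weak type $(1,1)$]{A singular Salem measure whose lacunary maximal operator is of weak type $(1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lacunary maximal operators, Salem measures, Weil bound, percolation on trees}

\begin{document}

\begin{abstract}
For every $d\ge1$, we give a deterministic construction of a probability measure on $\R^d$ that is supported on a compact null set, has Fourier dimension $d$, and whose maximal operator along any lacunary sequence of dilations is of weak type $(1,1)$. In particular, its lacunary dilates differentiate $L^1$. To our knowledge, no singular measure with Fourier decay was known to satisfy this endpoint bound. The digit sets of the construction are the squares in finite fields. The Weil bound gives the Fourier decay, and it also shows that the translates of the support meet any finite set at most as often, up to a constant, as a percolation on a tree does.
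\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a compactly supported Borel probability measure on $\R^d$. A sequence $(r_k)$ of positive numbers, indexed by an interval of $\Z$, is {\bf lacunary} if $r_{k+1}\ge\theta r_k$ for all $k$ and some $\theta>1$. The associated {\bf lacunary maximal operator} is
\[
\mathcal M_\mu f(x)=\sup_k\int|f(x-r_ky)|\,d\mu(y).
\]
Write $\wh\mu(\xi)=\int e^{-2\pi i\xi\cdot x}d\mu(x)$. We say that $\mu$ has {\bf Fourier decay} if $|\wh\mu(\xi)|\le C(1+|\xi|)^{-\alpha}$ for some $\alpha>0$. In that case $\mathcal M_\mu$ is bounded on $L^p$ for all $p>1$, by a theorem of Duoandikoetxea and Rubio de Francia \cite{DR}. When $\mu$ is singular, the endpoint $p=1$ is a long-standing problem.

The purpose of this paper is to show that the endpoint bound can hold for a singular measure, even for one with the largest possible Fourier dimension.

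\begin{theorem}\label{thm:main}
For every $d\ge1$ there is a deterministic probability measure $\mu$, supported on a compact subset of $\R^d$ of Lebesgue measure zero, with the following properties.
\begin{enumerate}
\item $|\wh\mu(\xi)|\le C_\alpha(1+|\xi|)^{-\alpha}$ for every $\alpha<d/2$. Thus $\mu$ is a Salem measure of dimension $d$.
\item For every lacunary sequence, every $f\in L^1(\R^d)$ and every $\lambda>0$,
\[
|\{x:\mathcal M_\mu f(x)>\lambda\}|\le C_{d,\theta}\,\lambda^{-1}\|f\|_1.
\]
\item If $f\in L^1_{\rm loc}(\R^d)$, then $\int f(x-r_ky)\,d\mu(y)\to f(x)$ for almost every $x$ as $r_k\to0$ along any given lacunary sequence.
\end{enumerate}
\end{theorem}

\subsection{The endpoint problem}
The model case is the surface measure on the sphere. Christ \cite{Ch88} proved that its lacunary maximal operator maps the Hardy space $H^1$ into $L^{1,\infty}$. Seeger, Tao and Wright \cite{STW03,STW04} obtained a weak type $L\log\log L$ inequality for the sphere and for related singular measures, and Cladek and Krause \cite{CK} came closer still to $L^1$ for the sphere. Seeger and Wright \cite{SW} proved Hardy space bounds for a class of general measures and collected the open problems. None of these results reaches $L^1$.

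In the opposite direction, Wright's Problems 14 and 15 asked whether Fourier decay alone gives the weak endpoint bounds on $L^1$ and $H^1$. Cen, Hong and Wu \cite{CHW} recently showed that it does not; see also Fu, Wang and Zhu \cite{FWZ}. On the line, the counterexample of \cite{CHW} is supported on a set of Fourier dimension one. This leaves the existence question.

\smallskip
{\bf (Qu 1):} Is there any singular measure with Fourier decay whose lacunary maximal operator is of weak type $(1,1)$?
\smallskip

Without decay there are trivial examples, such as $\delta_0$ and Lebesgue measure on a ball in a linear subspace. We know of no earlier example with decay in any dimension, and of no earlier non-atomic singular example on $\R$.

The situation on $\Z$ is better understood. Weak type $(1,1)$ bounds for sparse sequences were proved by Urban and Zienkiewicz \cite{UZ}, LaVictoire \cite{LaV} and Christ \cite{Ch11}, the last by means of the Weil bound. Those arguments use the fact that $\Z$ has a smallest scale. On $\R^d$, a function can interact with a singular measure at arbitrarily many scales at once.

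\subsection{Differentiation by singular measures}
{\L}aba and Pramanik \cite{LP} constructed random Cantor measures that differentiate $L^p(\R)$ along all dilations for $p>1$. Brokering Pinilla, Iosevich and Krause \cite{BIK} proved that self-similar Cantor measures with integer digits differentiate $L^2$ along their own lacunary scales.

\smallskip
{\bf (Qu 2):} Can the lacunary dilates of a non-atomic singular measure on $\R$ differentiate $L^1$?
\smallskip

Theorem \ref{thm:main} answers both {\bf (Qu 1)} and {\bf (Qu 2)} affirmatively. It does not decide the case of the sphere; see Remark \ref{rem:open}.

\subsection{Outline of the proof}
We start from the idea of Lai, Shi and Xie \cite{LSX}. They build a Cantor set on very widely separated scales and take the digit set at each scale from a finite field. They compare this digit set with the full one through the Weil bound, finite Fourier inversion and a Wiener norm estimate. We follow this scheme with two changes. Our digit set consists of the squares, so each step keeps half of the digits. We also apply the Weil bound to products of arbitrarily many translates of the digit set. Sections \ref{Sec2} and \ref{Sec3} contain the finite field estimates, and Section \ref{Sec4} gives the construction.

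The weak type bound rests on two estimates governed by essentially the same kernel,
\begin{equation}\label{eq:kernel}
\sum_n2^n\one_{\{|z|\le w_n\}},
\end{equation}
where $w_n$ is the $n$-th scale. In Section \ref{Sec5} we prove the Fourier decay and show that the autocorrelation of $\mu$ is dominated by such a kernel. Hence a measure $\sigma$ with small potential has $\sigma*\mu$ small in $L^2$. The use of autocorrelations in weak type estimates goes back to Fefferman \cite{Fe} and is central in \cite{Ch88,UZ,LaV}.

In Section \ref{Sec6} we show that if the potential of $\sigma$ is large on a set $S$, then the sum of $S$ and the Cantor set has small Lebesgue measure. This is the main new step. A union bound would need a single term of \eqref{eq:kernel} to be large, whereas we can use the whole sum. For percolation on a tree, the corresponding estimate is Lyons's theorem \cite{Ly}, which Peres \cite{Pe} applied to random subsets of $\R^d$. The Weil bound lets us transfer it to one fixed set, simultaneously for all $S$.

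In Section \ref{Sec7} we decompose $\sigma$ so that one of the two estimates applies to each piece at each dilation. This stopping time argument is in the spirit of \cite{Ch88,STW04}.

\subsection{Notation}
We use the maximum norm $|x|$ on $\R^d$, with closed balls $B(x,t)$. The symbol $|A|$ denotes Lebesgue measure for subsets of $\R^d$ and cardinality for sets of lattice points. Integer parts of vectors are taken coordinatewise, and $e(t)=e^{2\pi it}$. For a function $F$ we put $F^{(r)}(x)=r^{-d}F(x/r)$. The total mass of a measure is $\|\sigma\|$. We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $d$ and on any parameters shown as subscripts.

\section{Preliminaries on finite fields}\label{Sec2}

Let $p$ be an odd prime and $q=p^d$. Identify $\Z^d/p\Z^d$ with the additive group of $\F_q$, using the power basis given by the lexicographically first monic irreducible polynomial of degree $d$ over $\F_p$. Define $\eps_p:\Z^d\to\{1,-1\}$ by
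\[
\eps_p(a)=\begin{cases}1&\text{if the image of $a$ in $\F_q$ is a square (possibly $0$)},\\-1&\text{otherwise.}\end{cases}
\]
Our digit set is $\{a:\eps_p(a)=1\}$. The only deep result that we use is the following; see \cite[Theorem 5.41]{LN} for trivial $\psi$ and \cite[Chapter II, Theorem 2G]{Sch} for nontrivial $\psi$.

\begin{theorem}[Weil bound]\label{thm:weil}
Let $\eta$ be the quadratic character of $\F_q$, with $\eta(0)=0$, and let $\psi$ be any additive character. If $s\ge1$ and $h_1,\dots,h_s\in\F_q$ are distinct, then
\[
\Big|\sum_{x\in\F_q}\eta\big((x+h_1)\cdots(x+h_s)\big)\psi(x)\Big|\le s\sqrt q.
\]
\end{theorem}

By a {\bf box} we mean a product of $d$ nonempty intervals of integers, each with at most $p$ elements. The next lemma is the standard Wiener norm bound used to complete character sums; compare \cite[Section 3]{LSX}.

\begin{lemma}\label{lem:wiener}
If $J$ is a box, the indicator function of $J+p\Z^d$ can be written as $\sum_{v\in\{0,\dots,p-1\}^d}c_v\,e(v\cdot a/p)$ with $\sum_v|c_v|\le(2\log(2p))^d$.
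\end{lemma}

\begin{proof}
The coefficients factor over the coordinates, so we may take $d=1$. Then $|c_0|\le1$, and summing a geometric series gives $|c_v|\le1/(2\min\{v,p-v\})$ for $0<v<p$. Therefore $\sum_v|c_v|\le2+\log p\le2\log(2p)$.
\end{proof}

\section{The key Weil estimate}\label{Sec3}

Part (2) below says that the translates of $\eps_p$ behave like independent signs. There is no restriction on the number of translates, because the Weil bound is linear in $s$.

\begin{proposition}\label{prop:weil}
Let $H\subset\Z^d$ be a nonempty set whose elements are distinct modulo $p$.
\begin{enumerate}
\item For every $v\in\Z^d$,
\[
\Big|\sum_{a\in\{0,\dots,p-1\}^d}e(v\cdot a/p)\prod_{h\in H}\eps_p(a+h)\Big|\le2|H|\,p^{d/2}.
\]
\item Let $J$ be a box and $\delta=2p^{d/2}(2\log(2p))^d/|J|$. If $0\le c_h\le1$ for $h\in H$, then
\[
\Big|\frac1{|J|}\sum_{a\in J}\prod_{h\in H}\big(1-c_h-c_h\eps_p(a+h)\big)-\prod_{h\in H}(1-c_h)\Big|\le\delta\sum_{h\in H}c_h.
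\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1). The map $a\mapsto e(v\cdot a/p)$ is an additive character of $\F_q$. Replacing $\eps_p$ by $\eta$ changes at most $|H|$ terms, each by $1$. Now apply Theorem \ref{thm:weil}.

(2). By (1) and Lemma \ref{lem:wiener}, for every nonempty $H'\subset H$ the average of $\prod_{h\in H'}\eps_p(a+h)$ over $J$ has modulus at most $\delta|H'|$. Expanding the product, we bound the left-hand side by
\[
\delta\sum_{H'\subset H}|H'|\prod_{h\in H'}c_h\prod_{h\notin H'}(1-c_h).
\]
This sum is the expected size of a random set containing each $h$ independently with probability $c_h$. It therefore equals $\sum_hc_h$.
\end{proof}

\section{Construction of the target measure}\label{Sec4}

Let $n_0\ge100d$ be an integer depending only on $d$, to be fixed in Section \ref{Sec5}. Put $P_0=1$ and
\[
P_n=2^{(n+n_0)!}\quad(n\ge1),\qquad M_n=4^nP_n,\qquad\Gamma_n=2^nM_n\quad(n\ge0).
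\]
All of these are powers of $2$. We have $\Gamma_n\le P_n^2$ for $n\ge0$, and consequently
\begin{equation}\label{eq:scales}
P_n\ge2^{4n+4}M_{n-1},\qquad\Gamma_{n-1}^{4d}\le P_n^{8d/(n+n_0)}\le P_n^{1/10}\qquad(n\ge1).
\end{equation}
Let $p_n$ be the least prime larger than $4P_n$, so that $p_n<8P_n$. Fix a smooth $\varphi\ge0$ supported in $[0,1]^d$ with $\int\varphi=1$. For $n\ge1$ define
\[
\chi_n(x)=\eps_{p_n}(\lfloor P_nx\rfloor),\qquad u_n=\chi_n*\varphi^{(1/M_n)},
\]
and set
\begin{equation}\label{eq:mu}
\mu_0=\varphi,\qquad\mu_n=\mu_{n-1}(1+u_n),\qquad E_n=\supp\mu_n.
\end{equation}
Since $|u_n|\le1$, each $\mu_n$ is smooth and nonnegative, and the compact sets $E_n\subset[0,1]^d$ decrease. Up to a slight smoothing, step $n$ keeps the cubes of side $1/P_n$ indexed by squares and doubles the density on them. Unlike in a homogeneous Moran construction, the pattern is not repeated in each cube of the previous step.

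Theorem \ref{thm:main} will follow from the next statement.

\begin{theorem}\label{thm:detail}
The following hold, with constants independent of $N\ge0$.
\begin{enumerate}
\item $\frac12\le\int\mu_N\le\frac32$, and $|\wh{\mu_N}(\xi)|\lesssim_\alpha(1+|\xi|)^{-\alpha}$ for $0<\alpha<d/2$. The measures $\mu_N\,dx$ converge weakly to a measure $\mu_\infty$.
\item $|E_N|\lesssim2^{-N}$.
\item If $r_k\in[2^k,2^{k+1})$ for $k\in\Z$ and $\sigma$ is a finite positive combination of point masses, then
\[
\big|\big\{x:\sup_k\sigma*\mu_N^{(r_k)}(x)>1\big\}\big|\lesssim\|\sigma\|.
\]
\end{enumerate}
\end{theorem}

We prove parts (1), (2) and (3) in Sections \ref{Sec5}, \ref{Sec6} and \ref{Sec7} respectively.

\section{Proof of the Salem property}\label{Sec5}

Until $n_0$ is fixed below, the implied constants do not depend on it. For a multi-index $\beta$ of order $m$ we have $\|\partial^\beta u_j\|_\infty\lesssim_mM_j^m$. The Leibniz rule writes $\partial^\beta\mu_n$ as a sum of $(n+1)^m$ terms, each of size $\lesssim_m2^nM_n^m$. Hence
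\begin{equation}\label{eq:deriv}
\|\mu_n\|_\infty\lesssim2^n,\qquad\|\partial^\beta\mu_n\|_\infty\lesssim_m\Gamma_n^{m+1}.
\end{equation}

\begin{lemma}\label{lem:coeff}
Let $T=p_n/P_n\in(4,8)$. Let $\Phi$ be either $\chi_n$ or $\chi_n(\cdot)\chi_n(\cdot+z)$, where $1/P_n\le|z|\le2$. Then $\Phi$ is $T\Z^d$-periodic, and the coefficients of its Fourier series $\sum_vc_ve(v\cdot x/T)$ satisfy $|c_v|\le4P_n^{-d/2}$.
\end{lemma}

\begin{proof}
Writing $x=(a+t)/P_n$, we have
\[
c_v=p_n^{-d}\int_{[0,1)^d}\sum_{a\in\{0,\dots,p_n-1\}^d}\Phi\Big(\frac{a+t}{P_n}\Big)e\Big(-\frac{v\cdot(a+t)}{p_n}\Big)\,dt.
\]
For fixed $t$, the value of $\Phi$ is $\eps_{p_n}(a)$ or $\eps_{p_n}(a)\eps_{p_n}(a+h)$ with $h=\lfloor t+P_nz\rfloor$. In the second case $0<|h|\le2P_n+1<p_n$. Proposition \ref{prop:weil}(1) applies in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detail} (1)]
Put $\nu_n=\mu_n-\mu_{n-1}=\mu_{n-1}u_n$. With $c_v$ the coefficients of $\chi_n$,
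\[
\wh{\nu_n}(\xi)=\sum_{v\in\Z^d}c_v\,\wh\varphi\Big(\frac v{TM_n}\Big)\,\wh{\mu_{n-1}}\Big(\xi-\frac vT\Big).
\]
Here $|\wh\varphi(v/(TM_n))|\lesssim(1+|v|/M_n)^{-d}$. By \eqref{eq:deriv}, $|\wh{\mu_{n-1}}(\zeta)|\lesssim\Gamma_{n-1}^{2d+2}(1+|\zeta|)^{-2d-1}$. Also $1+|\xi|/M_n\le(1+|v|/M_n)(1+|\xi-v/T|)$. Lemma \ref{lem:coeff} therefore gives
\begin{equation}\label{eq:nu}
|\wh{\nu_n}(\xi)|\lesssim P_n^{-d/2}\,\Gamma_{n-1}^{4d}\,(1+|\xi|/M_n)^{-d}.
\end{equation}
By \eqref{eq:scales}, $\|\wh{\nu_n}\|_\infty\lesssim P_n^{-1/4}$. We now fix $n_0$ so large that this bound yields $\sum_n\|\wh{\nu_n}\|_\infty\le\frac12$. Then $\frac12\le\int\mu_N\le\frac32$ and $\wh{\mu_N}$ converges uniformly. As all supports lie in $[0,1]^d$, weak convergence follows.

If $0<\alpha<d/2$, then \eqref{eq:nu} implies
\[
|\wh{\nu_n}(\xi)|\lesssim P_n^{-d/2}\Gamma_{n-1}^{4d}M_n^\alpha\,(1+|\xi|)^{-\alpha}.
\]
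The factor in front equals $P_n^{\alpha-d/2+o(1)}$ as $n\to\infty$, so it is summable. This proves the decay.
\end{proof}

The same lemma controls the autocorrelation $A_n(z)=\int\mu_n(x)\mu_n(x+z)\,dx$.

\begin{proposition}\label{prop:auto}
For $n\ge1$ and $z\in\R^d$,
\[
|A_n(z)-A_{n-1}(z)|\lesssim2^n\one_{\{|z|\le2/P_n\}}+P_n^{-1/4}\one_{\{|z|\le1\}}.
\]
\end{proposition}

\begin{proof}
Both autocorrelations vanish for $|z|>1$. With $F(x)=\mu_{n-1}(x)\mu_{n-1}(x+z)$,
\begin{equation}\label{eq:Adiff}
A_n(z)-A_{n-1}(z)=\int F(x)\big(u_n(x)+u_n(x+z)+u_n(x)u_n(x+z)\big)\,dx.
\end{equation}
This is at most $3\|\mu_{n-1}\|_\infty\|\mu_{n-1}\|_1\lesssim2^n$ in modulus, which suffices when $|z|\le2/P_n$.

Let $2/P_n<|z|\le1$. Each of the three terms in the bracket is an average of translates of $\chi_n$, or of functions $\chi_n(\cdot)\chi_n(\cdot+z')$ with $|z'-z|\le1/M_n$. For such $z'$ we have $1/P_n\le|z'|\le2$. By \eqref{eq:deriv}, $|\wh F(\xi)|\lesssim\Gamma_{n-1}^{d+3}(1+|\xi|)^{-d-1}$. Lemma \ref{lem:coeff} and \eqref{eq:scales} now bound \eqref{eq:Adiff} by a constant times
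\[
P_n^{-d/2}\sum_{v\in\Z^d}|\wh F(v/T)|\lesssim P_n^{-d/2}\Gamma_{n-1}^{4d}\le P_n^{-1/4}.\qedhere
\]
\end{proof}

\section{The covering estimate}\label{Sec6}

Fix $N$, and put $w_n=1/(8M_n)$. For a finite positive measure $\sigma$ and $r>0$, define the {\bf potential}
\[
U_r\sigma(y)=r^{-d}\sum_{n=0}^N2^n\sigma\big(B(y,rw_n)\big).
\]
The aim of this section is the following bound, whose constant does not depend on $N$.

\begin{theorem}\label{thm:cover}
If $S\subset\R^d$ is finite and $U_r\sigma\ge\Lambda>0$ on $S$, then $|S+rE_N|\lesssim\|\sigma\|/\Lambda$.
\end{theorem}

Taking $S=\{0\}$, $\sigma=\delta_0$, $r=1$ and $\Lambda=2^N$ gives Theorem \ref{thm:detail} (2).

\subsection{Percolation on a tree}
A {\bf cell of level $n$} is a cube $M_n^{-1}(b+[0,1)^d)$, and $b\in\Z^d$ is its {\bf index}. Let $Q_n(y)$ be the cell of level $n$ containing $y$.

Let $S\subset[0,1)^d$ be finite and nonempty. The cells of levels $0,\dots,N$ that meet $S$ are called {\bf nodes}. Under inclusion they form a tree with root $Q_*=[0,1)^d$. Define $\pi(Q)=1$ for nodes of level $N$, and for the other nodes put
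\begin{equation}\label{eq:pi}
1-\pi(Q)=\prod_{Q'\text{ a child of }Q}\Big(1-\frac{\pi(Q')}2\Big).
\end{equation}
Thus $\pi(Q)$ is the probability that $Q$ is joined to level $N$ when each edge is kept independently with probability $1/2$. The next lemma is a form of the upper bound in Lyons's theorem \cite{Ly}. We include the short proof.

\begin{lemma}\label{lem:lyons}
Let $Q$ be a node of level $n$, and suppose that
\[
\sum_{m=n}^N2^{m-n}\sigma(Q_m(y))\ge\Lambda>0\qquad\text{for all }y\in S\cap Q.
\]
Then $\pi(Q)\le4\sigma(Q)/(\Lambda+\sigma(Q))$.
\end{lemma}

\begin{proof}
We use downward induction on $n$. The bound is trivial if $\Lambda\le3\sigma(Q)$, and this covers $n=N$. Otherwise put $W=\Lambda-\sigma(Q)>2\sigma(Q)$. Each child $Q'$ satisfies the hypothesis with $W/2$ in place of $\Lambda$. Hence
\[
1-\frac{\pi(Q')}2\ge\frac{1-x_{Q'}}{1+x_{Q'}},\qquad\text{where }x_{Q'}=\frac{2\sigma(Q')}W.
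\]
The sum $t$ of the numbers $x_{Q'}$ is at most $2\sigma(Q)/W<1$. For $x,x'\ge0$ we have
\[
\frac{1-x}{1+x}\cdot\frac{1-x'}{1+x'}=\frac{1-x-x'+xx'}{1+x+x'+xx'}\ge\frac{1-x-x'}{1+x+x'}.
\]
So \eqref{eq:pi} gives $\pi(Q)\le2t/(1+t)\le4\sigma(Q)/(W+2\sigma(Q))$, as claimed.
\end{proof}

\subsection{Comparison with the Cantor set}

\begin{proposition}\label{prop:compare}
With the notation above, $|S+E_N|\lesssim\pi(Q_*)$.
\end{proposition}

\begin{proof}
The set $S+E_N$ lies in $X=[0,2)^d$. To each $x\in X$ we attach a percolation configuration. Let $Q$ be a node of level $n\ge1$ with index $b$, and let $a$ be the index of $Q_n(x)$. With $L=M_n/P_n=4^n$, write
\[
a-b=L\gamma+\rho,\qquad\gamma\in\Z^d,\quad\rho\in\{0,\dots,L-1\}^d.
\]
Call $Q$ {\bf closed} at $x$ if all coordinates of $\rho$ are at least $2$ and $\eps_{p_n}(\gamma)=-1$. Otherwise call it {\bf open}. The root is always open. A node is {\bf alive} at $x$ if it and all its ancestors are open at $x$.

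Suppose that $Q$ is closed at $x$ and $y\in Q$. Then $x-y$ lies in the open cube $M_n^{-1}(a-b+(-1,1)^d)$. For $z$ in this cube and $z'\in[0,1/M_n]^d$ we have $\lfloor P_n(z-z')\rfloor=\gamma$. So $u_n=-1$ on the cube, and $x-y\notin E_N$. Consequently, if $x\in S+E_N$, then some node of level $N$ is alive at $x$.

Define
\[
G_n(x)=1-\prod_{Q\text{ of level }n\text{ alive at }x}(1-\pi(Q)).
\]
Then $0\le G_n\le1$, $G_0=\pi(Q_*)$, and $G_N=1$ on $S+E_N$. It is therefore enough to prove that
\begin{equation}\label{eq:step}
\int_XG_n\le(1+2\kappa_n+2\kappa_n^2)\int_XG_{n-1}\qquad(1\le n\le N),
\end{equation}
where $\kappa_n\lesssim2^{-n}$.

Fix a cell $I\subset X$ of level $n-1$. The set of alive nodes of level $n-1$ is the same for all $x\in I$. Let $\mathcal C$ be the set of their children, and put $t=\sum_{Q\in\mathcal C}\pi(Q)$. By \eqref{eq:pi}, $G_{n-1}$ takes on $I$ the constant value
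\begin{equation}\label{eq:G}
G=1-\prod_{Q\in\mathcal C}\Big(1-\frac{\pi(Q)}2\Big).
\end{equation}

Write the index of $Q_n(x)$ as $a=La'+s$ with $s\in\{0,\dots,L-1\}^d$. As $x$ runs over $I$, the pair $(a',s)$ is uniformly distributed on $J\times\{0,\dots,L-1\}^d$, where $J$ is a box of side $P_n/M_{n-1}$. Let $\delta_n$ be the number $\delta$ of Proposition \ref{prop:weil}(2) for this box and $p=p_n$. By \eqref{eq:scales}, $\delta_n\lesssim P_n^{-1/4}$.

Fix $s$. Call a node $Q\in\mathcal C$ with index $b$ {\bf special} if some coordinate of $s-b$ is congruent to $0$ or $1$ modulo $L$. Special nodes are open. Any other node of $\mathcal C$ is open exactly when
\[
\eps_{p_n}(a'+h)=1,\qquad\text{where }h=\lfloor(s-b)/L\rfloor.
\]
These shifts lie in $[-P_n,0]^d$, so distinct shifts are distinct modulo $p_n$. Let $\mathcal C_h$ be the set of non-special nodes of $\mathcal C$ with shift $h$, and put
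\[
c_h=\frac12\Big(1-\prod_{Q\in\mathcal C_h}(1-\pi(Q))\Big).
\]
Then
\begin{align*}
1-G_n(x)&=\prod_{Q\text{ special}}(1-\pi(Q))\prod_h\big(1-c_h-c_h\eps_{p_n}(a'+h)\big)\\
&\ge\prod_h\big(1-c_h-c_h\eps_{p_n}(a'+h)\big)-\sum_{Q\text{ special}}\pi(Q).
\end{align*}
We have $\sum_hc_h\le t$. The function $\tau\mapsto\prod_{Q\in\mathcal C_h}(1-\tau\pi(Q))$ is convex on $[0,1]$, so
\[
1-c_h\ge\prod_{Q\in\mathcal C_h}\Big(1-\frac{\pi(Q)}2\Big),\qquad\text{and hence}\qquad\prod_h(1-c_h)\ge1-G.
\]
Now average over $a'\in J$ using Proposition \ref{prop:weil}(2), and then average over $s$. Each node is special for a proportion at most $2d/L$ of the values of $s$. We obtain
\begin{equation}\label{eq:avg}
\frac1{|I|}\int_IG_n\le\min\{1,\;G+\kappa_n^2t\},\qquad\text{where }\kappa_n=(\delta_n+2d\,4^{-n})^{1/2}\lesssim2^{-n}.
\end{equation}

By \eqref{eq:G}, $(1-G)^{-1}\ge e^{t/2}\ge1+t/2$, that is, $t\le2G/(1-G)$. If $G\le1/(1+\kappa_n)$, this gives $\kappa_n^2t\le2\kappa_n(1+\kappa_n)G$. If $G>1/(1+\kappa_n)$, then $1\le(1+\kappa_n)G$. In both cases the minimum in \eqref{eq:avg} is at most $(1+2\kappa_n+2\kappa_n^2)G$. Summing over $I$ proves \eqref{eq:step}.
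\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
By scaling we may take $r=1$. We use the one-third trick. For $\tau\in\{0,1/3\}^d$, let $Q_n^\tau(y)$ be the cube containing $y$ among the cells of level $n$ translated by $\tau$. The sets $M_n^{-1}\Z$ and $1/3+M_n^{-1}\Z$ are at distance $1/(3M_n)>2w_n$. So for each $y$ and $n$ there is a $\tau$ with $B(y,w_n)\subset Q_n^\tau(y)$. It follows that $S$ is the union of the sets
\[
S^\tau=\Big\{y\in S:\sum_{n=0}^N2^n\sigma(Q_n^\tau(y))\ge2^{-d}\Lambda\Big\}.
\]
Let $Q$ be a unit cube of the grid translated by $\tau$ that meets $S^\tau$. After a translation, Proposition \ref{prop:compare} and Lemma \ref{lem:lyons} give $|(S^\tau\cap Q)+E_N|\lesssim\sigma(Q)/\Lambda$. Sum over $Q$ and $\tau$.
\end{proof}

\section{Proof of the weak type bound}\label{Sec7}

Fix $N$, $(r_k)$ and $\sigma$ as in Theorem \ref{thm:detail} (3). Write $K_k=\mu_N^{(r_k)}$ and $V_k=U_{2^k}$.

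\subsection{The decomposition}
Call a set $T\subset\supp\sigma$ {\bf $k$-heavy} if $V_k(\sigma|_T)\ge1$ at every point of $T$. A union of $k$-heavy sets is $k$-heavy. For large $k$ only the empty set is $k$-heavy, while for very negative $k$ every subset of $\supp\sigma$ is.

Going downward in $k$, let $S_k$ be the largest $k$-heavy subset of $\supp\sigma\setminus\bigcup_{j>k}S_j$. The sets $S_k$ partition $\supp\sigma$, and only finitely many are nonempty. Put
\[
\sigma_j=\sigma|_{S_j},\qquad R_k=\bigcup_{j<k}S_j.
\]
By the maximality of $S_k$, the set $R_k$ has no nonempty $k$-heavy subset.

\begin{lemma}\label{lem:light}
For all $j\in\Z$, $y\in\R^d$ and $t>0$,
\begin{gather}
\sigma\big(R_{j+1}\cap B(y,t)\big)\lesssim\max\{t,2^j\}^d,\label{eq:frost}\\
\sum_{n=0}^N2^{n-(j+1)d}(\sigma_j\times\sigma_j)\big\{|y-y'|\le2^{j+1}w_n\big\}\le2\|\sigma_j\|.\label{eq:energy}
\end{gather}
\end{lemma}

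\begin{proof}
Let $T$ be the part of $R_{j+1}$ in a cube of side $2^{j+1}w_0$. If $\sigma(T)\ge2^{(j+1)d}$, then the term $n=0$ alone makes $T$ a $(j+1)$-heavy set, which is impossible. Covering $B(y,t)$ by such cubes gives \eqref{eq:frost}.

Since $S_j\subset R_{j+1}$, no nonempty subset of $S_j$ is $(j+1)$-heavy. We can therefore list its points as $y_1,y_2,\dots$ in such a way that
\[
V_{j+1}\big(\sigma|_{\{y_i,y_{i+1},\dots\}}\big)(y_i)<1\qquad\text{for every }i.
\]
Multiply by $\sigma(\{y_i\})$ and sum over $i$. As the kernel is symmetric, the resulting sum is at least half of the left-hand side of \eqref{eq:energy}.
\end{proof}

\subsection{Small dilations}
For $k\le j$, the function $\sigma_j*K_k$ vanishes outside
\[
\Omega=\bigcup_{j\in\Z}\ \bigcup_{k\le j}\,(S_j+r_kE_N).
\]

\begin{lemma}\label{lem:exc}
$|\Omega|\lesssim\|\sigma\|$.
\end{lemma}

\begin{proof}
Let $\ell=j-k\ge0$. Every $y\in S_j$ satisfies
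\begin{equation}\label{eq:heavy}
\sum_{n=0}^N2^{n-jd}\sigma_j\big(B(y,2^jw_n)\big)\ge1.
\end{equation}
Let $S_{j,k}$ be the set of $y\in S_j$ for which the terms with $n>\ell/4$ contribute at least $1/2$. For such $n$, \eqref{eq:scales} gives $2^jw_n\le2^kw_{n-1}$. So these terms add up to at most $2^{1-\ell d}V_k\sigma_j(y)$. Since $U_{r_k}\sigma_j\ge2^{-d}V_k\sigma_j$, we get $U_{r_k}\sigma_j\gtrsim2^\ell$ on $S_{j,k}$. By Theorem \ref{thm:cover},
\[
\sum_j\sum_{k\le j}|S_{j,k}+r_kE_N|\lesssim\sum_j\sum_{\ell\ge0}2^{-\ell}\|\sigma_j\|\lesssim\|\sigma\|.
\]

Now let $y\in S_j\setminus S_{j,k}$ and $x\in y+r_kE_N$. For some $n\le\ell/4$, the $n$-th term of \eqref{eq:heavy} is at least $2^{-n-2}$. Put $t=3\cdot2^j4^{-n}$. Then $|x-y|+2^jw_n\le2^{k+1}+2^jw_n\le t$, and so
\[
\sigma(B(x,t))\ge\sigma_j\big(B(y,2^jw_n)\big)\ge2^{jd}4^{-n-1}\ge\tfrac14\,6^{-d}\,|B(x,t)|.
\]
Thus the Hardy--Littlewood maximal function of $\sigma$ is at least $\frac146^{-d}$ at $x$. The set of all such $x$ has measure $\lesssim\|\sigma\|$.
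\end{proof}

\subsection{Large dilations}
Let $g_j$ be the function equal to $\sigma_j(Q)/|Q|$ on each dyadic cube $Q$ of side $2^j$. Put $b_j=\sigma_j-g_j\,dx$ and $g=\sum_jg_j$. By \eqref{eq:frost},
\begin{equation}\label{eq:b}
\|g_j\|_\infty\lesssim1,\qquad|b_j|(B(y,t))\lesssim\max\{t,2^j\}^d.
\end{equation}

\begin{lemma}\label{lem:good}
$\|\sup_kg*K_k\|_2^2\lesssim\|\sigma\|$.
\end{lemma}

\begin{proof}
For a dyadic cube $Q$ of side $2^j$ we have $\int_Q\sum_{i\le j}g_i=\sigma(R_{j+1}\cap Q)\lesssim|Q|$. Since $g_j$ is constant on $Q$,
\[
\|g\|_2^2\le2\sum_j\int g_j\sum_{i\le j}g_i\lesssim\sum_j\|\sigma_j\|=\|\sigma\|.
\]
The rest is the standard argument of \cite{DR}. Put $c=\int\mu_N$ and $\omega=\mu_N-c\varphi$. By Theorem \ref{thm:detail} (1), $|\wh\omega(\xi)|\lesssim\min\{|\xi|,|\xi|^{-1/4}\}$. Plancherel's theorem then gives $\sum_k\|g*\omega^{(r_k)}\|_2^2\lesssim\|g\|_2^2$. Finally, $\sup_kg*\varphi^{(r_k)}$ is bounded by a constant times the Hardy--Littlewood maximal function of $g$.
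\end{proof}

\begin{lemma}\label{lem:bad}
If $\ell=k-j\ge1$, then $\|b_j*K_k\|_2^2\lesssim2^{-\ell/48}\|\sigma_j\|$.
\end{lemma}

\begin{proof}
Write $r=r_k$ and $b=b_j$. Let $m$ be the largest integer in $[0,N]$ with $P_m\le2^{\ell/12}$. Then
\begin{equation}\label{eq:split}
\|b*K_k\|_2^2=\|b*\mu_m^{(r)}\|_2^2+\sum_{m<n\le N}\iint(A_n-A_{n-1})^{(r)}(y-y')\,db(y)\,db(y').
\end{equation}

By \eqref{eq:deriv} and \eqref{eq:b}, $\|b*\mu_m^{(r)}\|_\infty\lesssim2^m\le\Gamma_m$. The measure $b$ has integral zero on each dyadic cube of side $2^j$, so
\[
\|b*\mu_m^{(r)}\|_1\lesssim2^{-\ell}\|\nabla\mu_m\|_1\|\sigma_j\|\lesssim2^{-\ell}\Gamma_m^2\|\sigma_j\|.
\]
Since $\Gamma_m^3\le P_m^6\le2^{\ell/2}$, the first term of \eqref{eq:split} is $\lesssim2^{-\ell/2}\|\sigma_j\|$.

For the other terms we use Proposition \ref{prop:auto}. By \eqref{eq:b}, the second summand in that proposition contributes $\lesssim P_n^{-1/4}\|\sigma_j\|$. In the first summand we use $|b|\le\sigma_j+g_j\,dx$. Each of the three products involving $g_j$ contributes $\lesssim2^nP_n^{-d}\|\sigma_j\|\le P_n^{-1/4}\|\sigma_j\|$. Moreover,
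\begin{equation}\label{eq:tail}
\sum_{m<n\le N}P_n^{-1/4}\lesssim2^{-\ell/48}
\end{equation}
by the choice of $m$. It remains to bound $\sum_{m<n\le N}T_n$, where
\[
T_n=2^{n-kd}(\sigma_j\times\sigma_j)\big\{|y-y'|\le2^{k+2}/P_n\big\}.
\]

If $n\ge\ell/4$, then \eqref{eq:scales} gives $2^{k+2}/P_n\le2^{j+1}w_{n-1}$. Hence $T_n$ is at most $2^{1-(\ell-1)d}$ times the term of index $n-1$ in \eqref{eq:energy}. These $T_n$ add up to $\lesssim2^{-\ell}\|\sigma_j\|$.

If $n<\ell/4$, then \eqref{eq:frost} gives $T_n\lesssim(2^nP_n^{-d}+2^{n-\ell})\|\sigma_j\|$. By \eqref{eq:tail}, these $T_n$ add up to $\lesssim(2^{-\ell/48}+2^{-3\ell/4})\|\sigma_j\|$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:detail} (3)]
Put $D_k=\sum_{j<k}b_j*K_k$. Outside $\Omega$ we have
\[
\sigma*K_k=\sum_{j<k}\sigma_j*K_k\le g*K_k+|D_k|.
\]
By Lemma \ref{lem:bad} and Young's inequality for sequences,
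\[
\Big\|\sup_k|D_k|\Big\|_2^2\le\sum_k\|D_k\|_2^2\lesssim\sum_k\Big(\sum_{j<k}2^{-(k-j)/96}\|\sigma_j\|^{1/2}\Big)^2\lesssim\|\sigma\|.
\]
The result now follows from Lemmas \ref{lem:exc} and \ref{lem:good} and Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu=\mu_\infty/\|\mu_\infty\|$. It is supported on $\bigcap_NE_N$, which is a compact null set by Theorem \ref{thm:detail} (2). Part (1) follows from Theorem \ref{thm:detail} (1).

For part (2), note that a lacunary sequence has at most $1+1/\log_2\theta$ terms in each interval $[2^k,2^{k+1})$. So it is enough to treat sequences with $r_k\in[2^k,2^{k+1})$, $k\in\Z$. We may also assume that $f\ge0$ and $\lambda=1$. We pass to the limit three times, each time using the following consequence of Fatou's lemma. If $F_{i,k}\to F_k$ almost everywhere as $i\to\infty$ for every $k$, then
\[
\big|\{\sup_kF_k>1\}\big|\le\liminf_{i\to\infty}\big|\{\sup_kF_{i,k}>1\}\big|.
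\]

First let $f$ be continuous with compact support. Approximate $f\,dx$ weakly by finite positive combinations of point masses with the same total mass. Since $\mu_N$ is continuous, Theorem \ref{thm:detail} (3) gives
\[
\big|\{\sup_kf*\mu_N^{(r_k)}>1\}\big|\lesssim\|f\|_1.
\]
Next let $N\to\infty$. The convolutions converge pointwise, so the same bound holds for $\mu_\infty$, and hence for $\mu$. Finally, approximate a general $f\ge0$ in $L^1$ by such functions. For each $k$ the averages converge in $L^1$, and along a diagonal subsequence they converge almost everywhere for all $k$. This proves part (2).

The convergence in part (3) is clear for continuous functions. It extends to $L^1$ by part (2) and density, and to $L^1_{\rm loc}$ because $\mu$ has compact support.
\end{proof}

\begin{rem}\label{rem:open}
The proof uses two features of the construction: the scales are widely separated, and the density only doubles at each step. Together they force the support to have full Hausdorff dimension. We do not know whether a measure with Fourier decay, supported on a set of dimension less than $d$, can satisfy Theorem \ref{thm:main} (2).
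\end{rem}

\end{document}
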